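\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,top=3.8cm,bottom=3.8cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathpazo,enumitem,cite,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\la}{\lambda}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\Abn}{\mathrm{Abn}}
\newcommand{\SAbn}{\mathrm{SAbn}}
\newcommand{\Max}{\mathrm{Max}}
\newcommand{\Sing}{\mathrm{Sing}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\begin{document}

\title{Abnormal minimizers and the closure\\ of the sub-Riemannian cut locus}
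\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We show that in a complete real-analytic sub-Riemannian manifold without strictly abnormal minimizers, the singular support of the distance from a point is the closure of the set of points reached by two minimizers. In particular, every abnormal minimizer lies in the closure of the cut locus. The first statement is also proved for some classes of structures with strictly abnormal minimizers. With no assumption on abnormal curves, we prove that the distance is analytic wherever it is locally semiconvex, and that in a nonabelian Carnot group the cut locus together with the origin is closed exactly when the group is of M\'etivier type.
\end{abstract}

\section{Introduction}

This paper is about the position of abnormal minimizers with respect to the sub-Riemannian cut locus. In models where the cut locus has been computed, cut points are seen to accumulate along abnormal minimizers, even along those which minimize for all times. We prove that this happens in wide classes of manifolds, for a topological reason which requires no knowledge of the geodesics.

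We first fix the setting. Throughout, $M$ is a connected real-analytic manifold of dimension $n$, and $\D\subset TM$ is an analytic bracket-generating distribution of rank at least two, with an analytic metric. The sub-Riemannian distance is assumed to be complete. We write $\D^2=\D+[\D,\D]$ and $\D^3=\D^2+[\D,\D^2]$. A point $x\in M$ is fixed, and $d$ is the distance from $x$. A \emph{minimizer} is a constant-speed length-minimizing curve $\gamma:[0,1]\to M$ with $\gamma(0)=x$. It is \emph{strictly abnormal} if it is not normal. We consider the following subsets of $M\setminus\{x\}$:
\begin{itemize}[nosep]
\item the cut locus $\Cut$, made of the endpoints of minimizers which admit no length-minimizing prolongation;
\item the Maxwell set $\Max$, made of the points reached by at least two minimizers;
\item the sets $\Abn$ and $\SAbn$ of endpoints of abnormal and of strictly abnormal minimizers;
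\item the singular support $\Sing$, made of the points in no neighborhood of which $d$ is smooth.
\end{itemize}
Closures of these sets are always taken in $M\setminus\{x\}$.

Our first result is the following.

\begin{theorem}[Closure of the Maxwell set]\label{main}
In every complete analytic sub-Riemannian manifold,
\begin{equation}\label{general}
\Sing=\Cut\cup\Abn=\overline{\Max\cup\SAbn}.
\end{equation}
In particular, if all minimizers from $x$ are normal, then
\begin{equation}\label{closure}
\overline{\Max}=\Cut\cup\Abn=\Sing.
\end{equation}
\end{theorem}

The first equality in \eqref{general} follows from standard facts, as observed in \cite{LZ} for step-two groups. The new statement is the second one. Formula \eqref{closure} applies to all analytic structures of step two, where minimizers are normal by the Goh condition \cite[Chapter~12]{ABB}. It applies also to the Engel and Cartan groups.

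For Riemannian manifolds, \eqref{closure} is the theorem of Bishop \cite{Bishop} and Wolter \cite{Wolter}. It is known as well when there are no abnormal minimizers; see \cite[Corollary~8.74]{ABB} and \cite{RT,BK}. In the presence of abnormal minimizers, the results we know of concern particular models. These include the Martinet structures \cite{ABCK,BT}, the Engel group \cite{ArS}, free step-two groups \cite{RS}, and the step-two groups whose cut locus is described in \cite{LZ}. Our starting point is the work of Montanari and Morbidelli \cite{MM} on Reiter-Heisenberg groups. From an explicit formula they deduce that $\Max$ is dense in $\Cut$, that $\Cut$ fails to be closed outside the Heisenberg case, and that the limit points which they exhibit are abnormal.

Our second result deals with the strictly abnormal minimizers left over in \eqref{general}.

\begin{theorem}[Strictly abnormal minimizers]\label{strict}
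Assume that
\begin{equation}\label{bracket}
\D^2_x\neq\D_x,\qquad\text{or}\qquad \D\text{ has rank two and }\D^3_x\neq\D_x.
\end{equation}
Let $\gamma$ be a strictly abnormal minimizer with $\gamma(1)\notin\overline{\Max}$. Then $\gamma$ belongs to an infinite, compact, connected family of abnormal minimizers, all having the same length and a common nonzero initial abnormal covector.

Consequently, \eqref{closure} holds in the following cases:
\begin{enumerate}[nosep,label=\textup{(\alph*)}]
\item $\D$ has rank two and $\D^3=TM$;
\item $M$ is a Carnot group of rank two with abelian commutator subgroup.
\end{enumerate}
\end{theorem}

Families of minimizers carry the $L^2$ topology of their controls. Case (a) contains the Martinet distribution, Engel distributions and $(2,3,5)$ distributions, with arbitrary analytic metrics. Case (b) contains groups of every step, among them all rank-two groups of step at most four. Strictly abnormal minimizers occur in both classes \cite{Montgomery,LS,GK}.

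The next statement needs no hypothesis on abnormal curves.

\begin{theorem}[Semiconvexity]\label{semiconvex}
Let $y\neq x$ be a point of a complete analytic sub-Riemannian manifold. The following are equivalent:
\begin{enumerate}[nosep]
\item $d$ is semiconvex, in local coordinates, in a neighborhood of $y$;
\item $d$ is analytic in a neighborhood of $y$;
\item $y\notin\Cut\cup\Abn$.
\end{enumerate}
\end{theorem}

Figalli and Rifford \cite{FR} asked whether the singularities of the distance are detected by the loss of semiconvexity. Barilari and Rizzi \cite{BR} proved this for structures without abnormal minimizers, and asked for a description of the set where semiconvexity fails in general \cite[Section~4.2]{BR}. Theorem~\ref{semiconvex} gives the answer for all analytic structures.

Finally, Rifford and Tr\'elat \cite[Lemma~2.11]{RT} showed that $\Cut\cup\{x\}$ is closed when $\Abn=\emptyset$. We prove the converse in two situations.

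\begin{theorem}[Closedness of the cut locus]\label{closed}
\leavevmode
\begin{enumerate}[nosep]
\item Assume that all minimizers from $x$ are normal, or that $\D$ has rank two and $\D^3=TM$. Then $\Max$ is a dense subset of $\Cut$, and $\overline{\Cut}=\Cut\cup\Abn$. The set $\Cut\cup\{x\}$ is closed if and only if $\Abn=\emptyset$.
\item Let $\G$ be a Carnot group of any step $\geq2$, and let $x=0$ be the identity. Then $\Cut\cup\{0\}$ is closed if and only if $\G$ is a M\'etivier group. In every other case, $\overline{\Cut}\setminus\Cut$ contains a horizontal half-line.
\end{enumerate}
\end{theorem}

Recall that a Carnot group with Lie algebra $V_1\oplus\dots\oplus V_s$ is a M\'etivier group if $s=2$ and the form $\mu([\cdot,\cdot])$ is nondegenerate on $V_1$ for each $\mu\in V_2^*\setminus\{0\}$.

\begin{remark}
We add three comments on the scope of these results.
\begin{enumerate}[nosep]
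\item We do not prove \eqref{closure} for every analytic structure. Under \eqref{bracket}, which holds at all points of an equiregular non-Riemannian manifold, a counterexample would have to contain a continuum of minimizers sharing one abnormal covector. We do not know whether such a continuum can stay away from $\overline{\Max}$. Structures which are only smooth are not treated.
\item In rank two, the endpoint of a strictly abnormal minimizer of corank one which is regular in the sense of \cite{LS} belongs to $\overline{\Max}$, whatever the step. See Subsection~\ref{ranktwo}.
\item Semiconvexity in Theorem~\ref{semiconvex} is meant on a neighborhood, as in \cite{LZ}. The pointwise version is false. In the product of $\R$ with the Heisenberg group, $d^2$ is bounded below by the square of the first coordinate, with equality along the abnormal line.
\end{enumerate}
\end{remark}

The paper is organized as follows. Section~\ref{prelim} contains notation, known facts and an index bound. In Section~\ref{normal} we prove Theorems~\ref{main} and~\ref{semiconvex}. The idea is that, if minimizers were unique near an abnormal point, the exponential map would collapse the abnormal covectors to a set of lower dimension and be a homeomorphism elsewhere. A linking number forbids this. In Section~\ref{strictsec} we prove Theorem~\ref{strict}, by means of Brouwer degree and a deformation of large covectors. Theorem~\ref{closed} is proved in Section~\ref{closedsec}. The Appendix contains the lemma on analytic sets used in Section~\ref{normal}.

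\section{Minimizers and their covectors}\label{prelim}

Here we collect the facts on extremals that we need, and we derive a necessary condition for minimality to be stable under perturbation of the covector.

\subsection{General facts}

Choose analytic sections $X_1,\dots,X_m$ of $\D$ such that, for every $q$, the map $v\mapsto X_v(q):=\sum_iv_iX_i(q)$ is an isometry from the orthogonal complement of its kernel in $\R^m$ onto $\D_q$. They are obtained by normalizing any finite spanning family of analytic sections. In a Carnot group we take a left-invariant orthonormal frame.

For $u\in L^2=L^2([0,1],\R^m)$, let $P^u_t$ be the flow of $X_{u(t)}$. Put
\[
\gamma_u(t)=P_t^u(x),\qquad E(u)=\gamma_u(1),\qquad J(u)=\tfrac12\|u\|^2,\qquad f=\tfrac12d^2 .
\]
The endpoint map $E$ is smooth. Minimizers ending at $q$ correspond bijectively to the minimum points of $J$ on $E^{-1}(q)$, and the minimum value is $f(q)$. If $Y^u_i(t)=(P_t^u)^{-1}_*X_i$ and $Y^u_v=\sum_iv_iY^u_i$, then
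\[
dE_uw=d_xP_1^u\int_0^1Y^u_{w(t)}(t)(x)\,dt .
\]
On $T_x^*M$ consider the nonnegative quadratic form
\[
G_u(\mu)=\int_0^1\sum_i\langle\mu,Y_i^u(t)(x)\rangle^2dt ,
\]
which depends continuously on $u\in L^2$. Its kernel $K(u)$ is the space of \emph{initial abnormal covectors} of $u$. The control $u$ is abnormal if $K(u)\neq\{0\}$.

Let $H=\frac12\sum_i\langle\cdot,X_i\rangle^2$ be the Hamiltonian. Its flow $e^{t\vec H}$ is complete. For $\la\in T_x^*M$, let $\gamma_\la$ be the projection of $e^{t\vec H}\la$, let $u_\la$ be its control, and let $\exp\la=\gamma_\la(1)$. These objects are analytic in $(t,\la)$. We have $u=u_\la$ if and only if
\begin{equation}\label{normaleq}
u_i(t)=\langle\la,Y_i^u(t)(x)\rangle\qquad(i=1,\dots,m).
\end{equation}
In terms of the final covector $p=e^{\vec H}\la$, this reads $u=dE_u^*p$. It follows that
\begin{equation}\label{fibre}
\{\la':u_{\la'}=u_\la\}=\la+K(u_\la),\qquad G_{u_\la}(\la)=\|u_\la\|^2=2H(\la).
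\end{equation}
By analyticity in $t$, a normal geodesic having an abnormal subarc is abnormal. We call $\la$ \emph{minimizing} if $\gamma_\la|_{[0,1]}$ is a minimizer. This is a closed condition, and it passes from $\la$ to $t\la$ for $0\leq t\leq1$.

We use the following known results.
\begin{enumerate}[label=\textup{(F\arabic*)},itemsep=2pt]
\item\label{F1} If $u_k$ are minimizing controls and $E(u_k)\to q$, then a subsequence converges strongly in $L^2$ to a minimizing control for $q$ \cite[Chapter~8]{ABB}.
\item\label{F2} If $H(\la_0)>0$, there is $s\in(0,1)$ such that $s\la$ is minimizing for all $\la$ near $\la_0$. This is the local minimality of normal geodesics \cite[Chapter~4]{ABB}. It is uniform in $\la$ because the calibrating solution of the eikonal equation, built by characteristics, depends smoothly on $\la$.
\item\label{F3} Call $q\neq x$ a \emph{smooth point} if it is reached by a unique minimizer, and this is $\gamma_\la$ for a regular point $\la$ of $\exp$. The set $\Sigma$ of smooth points is open and dense, and its complement in $M\setminus\{x\}$ is $\Sing$. Near a smooth point, the initial covector of the minimizer is a local inverse of $\exp$, and its final covector is $df$. See \cite{Agrachev} and \cite[Chapter~11]{ABB}.
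\item\label{F4} If $\gamma_\la$ has no abnormal subarcs and minimizes on $[0,T]$ for some $T>1$, then $\la$ is a regular point of $\exp$ \cite[Theorem~8.72]{ABB}.
\end{enumerate}
By \ref{F3}, $d$ is analytic on $\Sigma$. The set
\[
\A=\{\la\in T_x^*M:\ u_\la\text{ is abnormal}\}=\{\la:\det G_{u_\la}=0\}
\]
is the zero set of an analytic function on $T_x^*M$. By \eqref{fibre} it consists of critical points of $\exp$. Since $\Sigma\neq\emptyset$, analyticity shows that the regular points of $\exp$ are dense. In particular $\A$ is nowhere dense.

\subsection{An index bound}

For $\mu\in T_x^*M$ and $w\in L^2$ put
\begin{equation}\label{hessian}
Q_{u,\mu}(w)=\iint_{0<s<t<1}\big\langle\mu,[Y^u_{w(s)}(s),Y^u_{w(t)}(t)](x)\big\rangle\,ds\,dt .
\end{equation}
If $p=e^{\vec H}\la$ and $w\in\ker dE_{u_\la}$, then $\langle p,D^2E_{u_\la}(w,w)\rangle=Q_{u_\la,\la}(w)$; see \cite[Chapter~12]{ABB}. The next lemma is an elementary relative of the index conditions of Agrachev and Sarychev \cite{AS}.

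\begin{lemma}\label{index}
Let $u=u_\la$ and $\mu\in K(u)$. Assume that $Q_{u,\mu}$ is positive definite on a subspace $W\subset\ker dE_u$ of dimension $n+1$. Then, for all large $\sigma>0$, every neighborhood of $\la+\sigma\mu$ contains a covector which is neither minimizing nor in $\A$.
\end{lemma}

\begin{proof}
Fix coordinates near $E(u)$. For $\la'$ near $\la+\sigma\mu$, with final covector $p'$, consider the form
\[
w\mapsto\|w\|^2-\langle p',D^2E_{u_{\la'}}(w,w)\rangle .
\]
At $\la'=\la+\sigma\mu$ its restriction to $W$ is $\|w\|^2-Q_{u,\la}(w)-\sigma Q_{u,\mu}(w)$. This is negative definite for large $\sigma$, and it remains so for nearby $\la'$.

Choose such a $\la'$ outside $\A$. If it were minimizing, the second-order condition for a minimum under a regular constraint would make the form nonnegative on $\ker dE_{u_{\la'}}$. This kernel has codimension $n$, so it meets $W$ nontrivially, a contradiction.
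\end{proof}

\section{Uniqueness of normal minimizers implies analyticity}\label{normal}

In this section we prove Theorems~\ref{main} and~\ref{semiconvex}. Both rest on the following local statement.

\begin{proposition}\label{key}
Let $U\subset M\setminus\{x\}$ be open. Assume that each point of $U$ is reached by exactly one minimizer, and that this minimizer is normal. Then $U\subset\Sigma$. In particular, none of these minimizers is abnormal.
\end{proposition}

\begin{proof}
For $q\in U$ denote by $\gamma_q$ the minimizer and by $u_q$ its control. By \ref{F1}, the map $q\mapsto u_q$ is continuous. Let
\[
L=\{\la\in T_x^*M:\ \la\text{ is minimizing and }\exp\la\in U\}.
\]
By assumption, $\exp(L)=U$.

\step{Step 1. The set $L$ is open.}
Fix $s\in(0,1)$. We start with an observation. Let $\gamma:[0,1]\to M$ be a normal geodesic from $x$ which minimizes on $[0,s]$, and suppose that $\gamma(s)=\gamma_q(s)$ for some $q\in U$. Following $\gamma$ on $[0,s]$ and $\gamma_q$ on $[s,1]$, we get a minimizer ending at $q$. By uniqueness, $\gamma=\gamma_q$ on $[0,s]$. Both curves are analytic, so $\gamma=\gamma_q$ on $[0,1]$.

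Applied to $\gamma=\gamma_{q'}$, the observation shows that the continuous map $c_s:U\to M$, $c_s(q)=\gamma_q(s)$, is injective. By invariance of domain, $c_s(U)$ is open.

Now let $\la_0\in L$, and take $s$ from \ref{F2}. For $\la$ near $\la_0$, the curve $\gamma_\la$ minimizes on $[0,s]$ and $\gamma_\la(s)\in c_s(U)$. By the observation, $\gamma_\la=\gamma_q$ for some $q\in U$. Hence $\la\in L$.

\step{Step 2. The exponential map collapses $L\cap\A$.}
Suppose for contradiction that $L\cap\A\neq\emptyset$. Let $k\leq n-1$ be its dimension, and put $A=\exp(L\cap\A)$. By uniqueness, $A$ is the set of $q\in U$ such that $u_q$ is abnormal.

By \eqref{fibre}, through each point of $L\cap\A$ there passes a line which is contained in $L\cap\A$ and on which $\exp$ is constant. Write $L$ as a countable union of bounded open balls $B_j$. Each $\A\cap B_j$ is a bounded semianalytic set of dimension at most $k$, and all nonempty fibers of $\exp$ on it have positive dimension. Its image is therefore subanalytic of dimension at most $k-1$ (see \cite{BM} for subanalytic sets). Thus
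\begin{equation}\label{dimA}
A\text{ is a countable union of submanifolds of dimension at most }k-1 .
\end{equation}

Again by \eqref{fibre}, each point of $U\setminus A$ has exactly one preimage in $L$. So
\begin{equation}\label{homeo}
\exp:L\setminus\A\longrightarrow U\setminus A
\end{equation}
is a continuous bijection. Its domain is open by Step 1. By invariance of domain, $U\setminus A$ is open and \eqref{homeo} is a homeomorphism.

\step{Step 3. The linking argument.}
Choose a point of $L$ near which $\A$ is a $k$-dimensional manifold. Let $D\subset L$ be a small closed disc of dimension $n-k$, centered at this point, transverse to $\A$, and meeting $\A$ only at its center. We may assume that $\exp(D)$ lies in a coordinate ball contained in $U$. In these coordinates, by \eqref{dimA}, the set
\[
\{a-\exp\la:\ a\in A,\ \la\in D\}\subset\R^n
\]
is a countable union of smooth images of manifolds of dimension at most $(k-1)+(n-k)=n-1$. It has measure zero.

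Take $v$ outside this set. Then $\exp(D)+v$ does not meet $A$. The compact set $\exp(\partial D)$ lies in the open set $U\setminus A$. Hence, if $v$ is small, $\exp(D)+v\subset U$ and $\exp(\partial D)+tv\subset U\setminus A$ for $0\leq t\leq1$. Therefore $\exp|_{\partial D}$ extends to a continuous map $D\to U\setminus A$.

Composing with the inverse of \eqref{homeo}, we extend the inclusion of $\partial D$ to a continuous map $D\to T_x^*M\setminus\A$. This contradicts Lemma~\ref{link}. We conclude that $L\cap\A=\emptyset$.

\step{Step 4. Conclusion.}
Let $\la\in L$. By Step 3, $\gamma_\la$ has no abnormal subarcs. By Step 1, $T\la\in L$ for some $T>1$. By \ref{F4}, $\la$ is a regular point of $\exp$. Hence $\exp\la\in\Sigma$.
\end{proof}

\begin{remark}
Step 3 uses the global topology of $T_x^*M$. The blow-down of the M\"obius band onto the plane is analytic, collapses a curve, and is a homeomorphism elsewhere. Thus the collapsing found in Step 2 is not contradictory in itself.
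\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}]
By \ref{F3}, the minimizer to a smooth point is not abnormal and can be prolonged. So $\Cut\cup\Abn\subset\Sing$.

Conversely, let $y\neq x$ be outside $\Cut\cup\Abn$. Take a minimizer to $y$ and a length-minimizing prolongation of it. Appending the added arc to any minimizer to $y$ gives a length-minimizing curve. This curve contains a nonabnormal arc, so it is not abnormal. It is therefore normal and analytic. All these curves share their last arc, so they coincide. Thus the minimizer to $y$ is unique, and $y\in\Sigma$ by \ref{F4}.

Finally, $\Sing$ is closed and contains $\Max\cup\SAbn$. The complement of $\overline{\Max\cup\SAbn}$ satisfies the hypotheses of Proposition~\ref{key}, so it is contained in $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{semiconvex}]
Items 2 and 3 are equivalent by Theorem~\ref{main} and \ref{F3}, and item 2 implies item 1.

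Assume that $d$ is semiconvex on an open set $U\not\ni x$, and let $q\in U$. There is a smooth function touching $d$ from below at $q$. Since $d(q)>0$, there is also a smooth $\psi$ touching $f$ from below at $q$. Any minimizing control $u$ for $q$ is then a local minimum of $J-\psi\circ E$, so that $u=dE_u^*\,d_q\psi$. Hence $u$ is normal, and it is determined by integrating $\vec H$ backwards from $d_q\psi$. Proposition~\ref{key} gives $U\subset\Sigma$.
\end{proof}

\section{Strictly abnormal minimizers}\label{strictsec}

This section proves Theorem~\ref{strict}. Strictly abnormal minimizers may branch, even in analytic manifolds \cite{RSS}, so Step 1 above is not available. We replace it with a degree argument.

\subsection{Stability of minimality}

Let $U\subset M\setminus\{x\}$ be an open set disjoint from $\Max$. As before, $u_q$ is the minimizing control for $q\in U$, and it depends continuously on $q$. Put
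\[
\Lambda_0=\{\la:\ \la\text{ is minimizing and }\exp\la\in U\cap\Sigma\},\qquad
\Lambda=\overline{\Lambda_0}\cap\exp^{-1}(U).
\]
All covectors in $\Lambda$ are minimizing.

\begin{proposition}\label{degree}
The set $\Lambda$ is open. Hence it is a union of connected components of $\exp^{-1}(U)$.
\end{proposition}

\begin{proof}
Let $\la_0\in\Lambda$. Take coordinates near $y=\exp\la_0$, and write $e^{\vec H}\la=(q(\la),p(\la))$.

\step{Step 1. A parametrization of the covectors.}
The map $(q,p)$ is a Lagrangian immersion, so $dp^Tdq$ is symmetric and
\[
(dp-i\,dq)^*(dp-i\,dq)=dp^Tdp+dq^Tdq>0 .
\]
The polynomial $c\mapsto\det(dp-c\,dq)(\la_0)$ is therefore not identically zero. Fix a real $c$ which is not a root. Then $\pi(\la)=p(\la)-c\,q(\la)$ is a diffeomorphism from a neighborhood $N$ of $\la_0$ onto an open set. Denote its inverse by $\xi\mapsto\la_\xi$.

Since $e^{\vec H}$ is a homeomorphism of $T^*M$, there are a closed ball $B\subset U$ centered at $y$ and an open ball $P\subset\pi(N)$ centered at $\pi(\la_0)$ with the following property: every $\la\in T_x^*M$ with $q(\la)\in B$ and $p(\la)-c\,q(\la)\in P$ belongs to $N$. Shrinking $P$, we also arrange that $\exp\la_\xi$ is interior to $B$ for all $\xi\in P$.

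\step{Step 2. A finite-dimensional equation for minimality.}
For $\xi\in P$ let $\psi_\xi(q)=\xi\cdot q+\frac c2|q|^2$ and $\Phi_\xi=J-\psi_\xi\circ E$. The gradient of $\Phi_\xi$ at $u_q$ is
\[
g_\xi(q)=u_q-dE_{u_q}^*(\xi+cq)\in L^2,\qquad q\in B .
\]
It vanishes exactly when $u_q$ is normal with final covector $\xi+cq$. By Step 1, this means that $\la_\xi$ is minimizing and $q=\exp\la_\xi$.

The set $\{u_q:q\in B\}$ is compact. Thus the second derivatives of $\Phi_\xi$ are bounded near it, uniformly in $\xi\in P$. For a small fixed $\tau>0$ we get
\begin{equation}\label{descent}
\Phi_\xi\big(u_q-\tau g_\xi(q)\big)\leq\Phi_\xi(u_q)-\tfrac\tau2\|g_\xi(q)\|^2\qquad(q\in B,\ \xi\in P).
\end{equation}
Define
\[
V_\xi(q)=q-E\big(u_q-\tau g_\xi(q)\big)\in\R^n ,
\]
which is continuous in $(\xi,q)$. If $g_\xi(q)=0$, then $V_\xi(q)=0$. Conversely, if $V_\xi(q)=0$, the two controls in \eqref{descent} have the same endpoint. Since $u_q$ minimizes $J$ among such controls, $g_\xi(q)=0$.

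Thus $V_\xi$ has a zero in $B$ if and only if $\la_\xi$ is minimizing, and the only possible zero is $\exp\la_\xi$. In particular $V_\xi\neq0$ on $\partial B$, and the Brouwer degree $\deg(V_\xi,B,0)$ does not depend on $\xi\in P$.

\step{Step 3. The degree is not zero.}
Since $\la_0\in\overline{\Lambda_0}$, there is $\xi\in P$ with $\la_\xi\in\Lambda_0$. Let $q_1=\exp\la_\xi$. By \ref{F3}, near $q_1$ the control $u_q$ is smooth in $q$, and
\[
g_\xi(q)=dE_{u_q}^*\big(df(q)-\xi-cq\big).
\]
Using $E(u_q)=q$, we obtain
\[
dV_\xi(q_1)=\tau\,dE_{u_{q_1}}dE_{u_{q_1}}^*\big(D^2f(q_1)-cI\big).
\]
The matrix $dE_{u_{q_1}}dE_{u_{q_1}}^*$ is invertible because $u_{q_1}$ is not abnormal. The last factor is invertible because $(D^2f-cI)\,dq=d\pi$ at $\la_\xi$. So the degree is $\pm1$.

It follows that the neighborhood $\{\la_\xi:\xi\in P\}$ of $\la_0$ consists of minimizing covectors with endpoint in $U$. Regular points of $\exp$ are dense in it, and they belong to $\Lambda_0$ because $U\cap\Max=\emptyset$. Hence this neighborhood is contained in $\Lambda$.
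\end{proof}

\subsection{Large covectors which are not minimizing}

Fix a norm on $T_x^*M$, and let $\D_x^\perp=\{H=0\}\cap T_x^*M$ be the annihilator of $\D_x$.

\begin{lemma}\label{cone}
Assume \eqref{bracket}. For every unit covector $\mu\in\D_x^\perp$ and every $r>0$, there are nonminimizing covectors $\la'_k$ with
\[
2H(\la'_k)=r^2,\qquad|\la'_k|\to\infty,\qquad\la_k'/|\la_k'|\to\mu .
\]
\end{lemma}

\begin{proof}
Suppose not. Then there are an open cone $C\ni\mu$ and $R>0$ such that
\begin{equation}\label{allmin}
\text{every $\la\in C$ with $|\la|>R$ and $2H(\la)=r^2$ is minimizing.}
\end{equation}

\step{Case 1: $\D_x^2\neq\D_x$.}
Choose $\nu\in C\cap\D_x^\perp$ and $a,b\in\R^m$ with $\langle\nu,[X_a,X_b](x)\rangle>0$. Then $\nu\in K(0)$. If $w=\dot z$ with $z\in C_c^\infty((0,1),\R^m)$, then $w\in\ker dE_0$, and \eqref{hessian} gives
\[
Q_{0,\nu}(w)=\int_0^1\langle\nu,[X_{z(t)},X_{\dot z(t)}](x)\rangle\,dt .
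\]
This is positive for $z(t)=\phi(t)(a\cos t+b\sin t)$ with $\phi\not\equiv0$. Using $n+1$ functions $\phi$ with disjoint supports, we can apply Lemma~\ref{index} with $\la=0$. For large $\sigma$ we find a nonminimizing $\la$ so close to $\sigma\nu$ that $\la\in C$, $|\la|>R$ and $2H(\la)<r^2$.

We have $H(\la)>0$, since constant curves are minimizers. So $2H(T\la)=r^2$ for some $T>1$. By \eqref{allmin}, $T\la$ is minimizing, and then so is $\la$. This is a contradiction.

\step{Case 2: $\D$ has rank two and $\D_x=\D_x^2\neq\D_x^3$.}
Take an orthonormal frame $Z_1,Z_2$ near $x$. Let $h_i$, $h_{12}$, $h_{i12}$ be the fiberwise linear functions on $T^*M$ associated with $Z_i$, $[Z_1,Z_2]$, $[Z_i,[Z_1,Z_2]]$. Choose $\nu\in C\cap\D_x^\perp$ such that
\[
\alpha:=(h_{112}(\nu),h_{212}(\nu))\neq0 .
\]
Choose $\la_*\in T_x^*M$ with $(h_1,h_2)(\la_*)=r\alpha/|\alpha|$. By \eqref{allmin}, $\la_*+k\nu$ is minimizing for large $k$.

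Along the corresponding extremal, for small times, write
\[
v_k=(h_1,h_2)=r(\cos\theta,\sin\theta),\qquad a=(a_1,a_2)=k^{-1}(h_{112},h_{212}).
\]
Hamilton's equations give
\[
\dot\theta=h_{12},\qquad\ddot\theta=kr\,(a_1\cos\theta+a_2\sin\theta).
\]
The covector solves a linear equation with bounded coefficients, so it stays of size $O(k)$. Hence $\dot a$ is bounded uniformly in $k$. The same is then true of the derivative of
\[
e=\frac{\dot\theta^2}{2k}-r(a_1\sin\theta-a_2\cos\theta).
\]
Since $\nu$ annihilates $\D_x^2$, the value $\dot\theta(0)$ does not depend on $k$. Thus $a(0)\to\alpha$ and $e(0)\to0$. So there is $\tau>0$ such that, for large $k$,
\[
|a|\geq\tfrac12|\alpha|,\qquad|e|\leq\tfrac14r|\alpha|\qquad\text{on }[0,2\tau].
\]

Let $t_k\in[0,\tau]$ be arbitrary. Modulo $2\pi$, a subsequence of $s\mapsto\theta(t_k+s/\sqrt k)$ converges in $C^1([0,1])$ to a solution of the pendulum equation $\theta''=r(a_1\cos\theta+a_2\sin\theta)$ with constant $a$. The energy of this solution has modulus at most $\frac12r|a|$, while equilibria have energy $\pm r|a|$. So the limit is not constant. Consequently there is $\delta>0$ such that, for large $k$,
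\[
\int_0^1|v_k(t+s/\sqrt k)-v_k(t)|^2ds\geq\delta\qquad\text{for all }t\in[0,\tau].
\]
Integrating in $t$, we see that translations are not equicontinuous in $L^2$ on the sequence $(v_k)$. But this sequence is precompact in $L^2(0,2\tau)$ by \ref{F1}, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{strict}}\label{ranktwo}

\begin{proof}[Proof of the first assertion]
Let $y=\gamma(1)$ and $r=d(y)$. Take an open neighborhood $U\subset M\setminus\{x\}$ of $y$ disjoint from $\Max$, and a closed coordinate ball $B\subset U$ centered at $y$.

By \ref{F3} there are $\la_k\in\Lambda_0$ with $\exp\la_k\to y$. We have $|\la_k|\to\infty$, since otherwise $\gamma$ would be normal. Passing to a subsequence, $\la_k/|\la_k|\to\mu$. Since $2H(\la_k)\to r^2$, we have $\mu\in\D_x^\perp$. Let $\la'_k$ be given by Lemma~\ref{cone}.

Split $T_x^*M=F\oplus\D_x^\perp$. Then $2H$ depends only on the $F$-component, it is positive definite on $F$, and $\dim F\geq2$. Join $\la_k$ to $\la_k'$ by a path whose $\D_x^\perp$-component is a segment, and along which $2H$ stays between $2H(\la_k)$ and $r^2$. Uniformly along these paths, as $k\to\infty$,
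\begin{equation}\label{paths}
2H(\la)\to r^2,\qquad|\la|\to\infty,\qquad\la/|\la|\to\mu .
\end{equation}

The $k$-th path starts in $\Lambda$ and ends outside $\Lambda$. By Proposition~\ref{degree}, its image under $\exp$ leaves $U$. Stop the path when this image first meets $\partial B$. The stopped path lies in $\Lambda$, and its image is a compact connected set $\Gamma_k\subset B$. A subsequence of $\Gamma_k$ converges in the Hausdorff metric to a compact connected set $\Gamma$, which contains $y$ and meets $\partial B$.

Let $q\in\Gamma$. Then $q=\lim\exp\la''_k$, where the $\la_k''$ are minimizing and satisfy \eqref{paths}. By continuity, $u_{\la''_k}\to u_q$, so $\|u_q\|=r$. By \eqref{fibre},
\[
G_{u_q}(\mu)=\lim_k\frac{2H(\la_k'')}{|\la_k''|^2}=0 .
\]
Hence $\mu\in K(u_q)$, and $\{u_q:q\in\Gamma\}$ is the required family.
\end{proof}

\begin{proof}[Proof of \textup{(a)} and \textup{(b)}]
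We may assume $\D\neq TM$, so that \eqref{bracket} holds. We show that only finitely many minimizers of length $r>0$ have a given initial abnormal covector $\mu\neq0$. Then $\SAbn\subset\overline{\Max}$ by the first assertion, and \eqref{closure} follows from \eqref{general}.

(a) Use a local orthonormal frame, with the notation of Lemma~\ref{cone}. Let $(v_1,v_2)$ be the control in this frame. Along the abnormal lift, $h_1=h_2=0$. Differentiating, we get first $h_{12}=0$ and then $v_1h_{112}+v_2h_{212}=0$. Since $\D^3=TM$, we have $(h_{112},h_{212})\neq0$. So the lift runs along an integral curve of the nonvanishing analytic vector field $h_{212}\vec h_1-h_{112}\vec h_2$, as in \cite{LS}.

A minimizer is injective and has constant speed. It is therefore analytic, and it is determined by $\mu$, by $r$ and by the choice of an orientation.

(b) In a Carnot group, $Y_i^u(t)=\Ad_{\gamma_u(t)}X_i$. Differentiating the identities $\langle\mu,\Ad_{\gamma(t)}X_i\rangle=0$ gives $\langle\mu,\Ad_{\gamma(t)}[X_1,X_2]\rangle=0$. The commutator subgroup is abelian, so the left-hand side depends only on the projection $(z_1,z_2)\in\R^2$ of $\gamma(t)$. It equals
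\[
\big\langle\mu,e^{z_1\ad X_1}e^{z_2\ad X_2}[X_1,X_2]\big\rangle .
\]
This polynomial is not identically zero. Indeed, $\mu\neq0$ vanishes on $V_1$, and the brackets $(\ad X_1)^i(\ad X_2)^j[X_1,X_2]$ span the derived algebra.

Hence the projection of $\gamma$ lies in a fixed plane algebraic curve, which is a locally finite graph. A loop contained in a subtree of this graph lifts to a closed horizontal curve. So the projection of a minimizer never backtracks. There are only finitely many such paths of length $r$ starting at the origin.
\end{proof}

The argument for (a) uses only that $(h_{112},h_{212})\neq0$ along the lift, which is the regularity condition of \cite{LS}. In any step, it shows that a regular abnormal minimizer is isolated among the minimizers with the same length and the same initial covector. If it is strictly abnormal of corank one, its endpoint therefore lies in $\overline{\Max}$.

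\section{Closedness of the cut locus}\label{closedsec}

We now prove Theorem~\ref{closed}. Note that an interior point of a minimizer is never in $\Cut$, because the remaining arc prolongs every minimizer ending at that point.

\begin{proof}[Proof of Theorem~\ref{closed}, item 1]
In both cases \eqref{closure} holds and all minimizers from $x$ are analytic. Suppose that two minimizers end at $y$ and that one of them can be prolonged. The same arc then prolongs both, and analyticity makes them coincide. Hence $\Max\subset\Cut$. By \eqref{closure},
\[
\overline{\Max}=\overline{\Cut}=\Cut\cup\Abn .
\]
If $\Abn=\emptyset$, this shows that $\Cut\cup\{x\}$ is closed. Otherwise, the interior points of an abnormal minimizer belong to $\overline{\Cut}\setminus\Cut$.
\end{proof}

For Carnot groups of arbitrary step we need an abnormal line whose second variation is nontrivial. The existence of abnormal minimizers outside the M\'etivier class is known; see \cite{Rizzi}. We identify $V_1$ with $\R^m$, and we extend covectors on a layer by zero on the other layers.

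\begin{lemma}\label{line}
Let $\G$ be a Carnot group of step $\geq2$ which is not of M\'etivier type. Then there are a nonzero constant control $u\equiv X\in V_1$ and $\mu\in K(u)$ such that $Q_{u,\mu}$ is positive definite on an $(n+1)$-dimensional subspace of $\ker dE_u$.
\end{lemma}

\begin{proof}
For $u\equiv X$ we have $Y^u_v(t)=e^{t\ad X}v$. We use variations $w=\dot z$ with $z\in C_c^\infty((0,1),V_1)$.

If the step is two, there are $\mu\in V_2^*\setminus\{0\}$ and $X\neq0$ with $\mu([X,V_1])=0$. Then $\mu\in K(u)$, and
\begin{equation}\label{Qtwo}
Q_{u,\mu}(\dot z)=\int_0^1\beta(z,\dot z)\,dt,\qquad\beta=\mu([\cdot,\cdot])\neq0 .
\end{equation}

If the step is at least three, take any $\mu\in V_3^*\setminus\{0\}$. For $X\in V_1$ put $\beta_X(Y,Z)=\mu([Y,[X,Z]])$, and let $N=\{X:\beta_X=0\}$. The expression $\beta_X(Y,Z)$ is not identically zero and is skew in $(X,Z)$, so $\dim N^\perp\geq2$. Define $v(X)\in V_1$ by
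\[
\langle v(X),Z\rangle=\mu([X,[X,Z]])\qquad(Z\in V_1).
\]
Then $v(X)\in N^\perp$, $v(X)\perp X$ and $v(-X)=v(X)$. If $v$ had no zero on the unit sphere of $N^\perp$, then $v/|v|$ would be an even self-map of this sphere homotopic to the identity. This is impossible, since even maps have even degree.

So there is a unit vector $X\in N^\perp$ with $v(X)=0$. For $u\equiv X$ this means $\mu\in K(u)$. Moreover $\beta:=\beta_X\neq0$, and \eqref{hessian} gives
\begin{equation}\label{Qthree}
Q_{u,\mu}(\dot z)=\iint_{s<t}\Big(t\,\beta(\dot z(s),\dot z(t))-s\,\beta(\dot z(t),\dot z(s))\Big)ds\,dt=2\int_0^1t\,\beta(z,\dot z)\,dt .
\end{equation}

In both \eqref{Qtwo} and \eqref{Qthree}, each subinterval supports some $z$ with $Q_{u,\mu}(\dot z)\neq0$. If $\beta$ is skew, take $z=\phi(t)(Y\cos t+Z\sin t)$ with $\beta(Y,Z)\neq0$. Otherwise we are in \eqref{Qthree}, and $z=\phi(t)Y$ with $\beta(Y,Y)\neq0$ gives the value $-\beta(Y,Y)\int\phi^2$.

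Functions $z$ with disjoint supports are orthogonal for $Q_{u,\mu}$. Among $4n+1$ of them, $2n+1$ give values of the same sign. Replacing $\mu$ by $-\mu$ if needed, $Q_{u,\mu}$ is positive definite on a space of dimension $2n+1$. Its intersection with $\ker dE_u$ has dimension at least $n+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}, item 2]
In a M\'etivier group $\Abn=\emptyset$, and item 1 applies.

Otherwise take $X$ and $\mu$ from Lemma~\ref{line}. The line $t\mapsto e^{tX}$ is a normal geodesic and minimizes for all times, so it contains no cut point. By Lemma~\ref{index}, this line has an initial covector $\la_0$ which is a limit of nonminimizing covectors $\la_k\notin\A$. Let $t_k<1$ be the last time up to which $\gamma_{\la_k}$ minimizes. By \ref{F2}, $t_k$ stays away from $0$.

A length-minimizing prolongation of $\gamma_{\la_k}|_{[0,t_k]}$ would be nonabnormal, hence analytic, hence an arc of $\gamma_{\la_k}$. By the choice of $t_k$ there is none. So $\gamma_{\la_k}(t_k)\in\Cut$.

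A subsequence of these points converges to $e^{tX}$ for some $t>0$. Since $\Cut$ is invariant under dilations, the whole half-line $\{e^{tX}:t>0\}$ lies in $\overline{\Cut}\setminus\Cut$.
\end{proof}

\appendix
\section{Appendix}

We prove here the property of analytic sets used in Proposition~\ref{key}. It follows from two classical theorems. A subset of $\R^n$ is called \emph{C-analytic} if it is the zero set of a real-analytic function defined on all of $\R^n$.
\begin{itemize}[itemsep=2pt]
\item (Whitney and Bruhat \cite{WB}.) A C-analytic set $Z$ of dimension $j$ contains a C-analytic set $Z'$ of smaller dimension such that $Z\setminus Z'$ is a $j$-dimensional manifold.
\item (Borel and Haefliger \cite{BH}.) A closed real-analytic set $Z$ of dimension $k$ has a fundamental class in $k$-dimensional homology with closed supports and coefficients in $\mathbb Z/2$. This class restricts to the generator at each point where $Z$ is a $k$-dimensional manifold.
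\end{itemize}

\begin{lemma}\label{link}
Let $\A\subsetneq\R^n$ be C-analytic, and let $a\in\A$ be a point near which $\A$ is an analytic manifold of dimension $k$. Let $D$ be a closed $(n-k)$-disc centered at $a$, transverse to $\A$, with $D\cap\A=\{a\}$. Then the inclusion of $\partial D$ does not extend to a continuous map $D\to\R^n\setminus\A$.
\end{lemma}

\begin{proof}
We first find a C-analytic set $Z\subset\A$ of dimension $k$ which agrees with $\A$ near $a$. Start from $Z=\A$. If $\dim Z=j>k$, the $j$-dimensional manifold $Z\setminus Z'$ has no points near $a$, and we replace $Z$ by $Z'$. After finitely many steps, $\dim Z=k$.

Suppose that an extension exists. Together with $D$, it forms a compact $(n-k)$-cycle modulo $2$ which meets $Z$ only at $a$, transversally. Its intersection number with the fundamental class of $Z$ is $1$. But $n-k\geq1$, so this cycle is a boundary in $\R^n$, and the intersection number is $0$. This contradiction proves the lemma.
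\end{proof}

\end{document}
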